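\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}[equation]{Theorem}
\numberwithin{equation}{section}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\cC{{\mathcal C}}
\def\cM{{\mathcal M}}
\def\Tb{{\overline T}}
\def\eps{\varepsilon}
\def\Map{\operatorname{Map}}
\def\Hom{\operatorname{Hom}}
\def\rk{\operatorname{rank}}

\begin{document}
\title[Free actions on products of spheres]
{Free actions of elementary abelian $p$-groups on products of spheres: an almost linear bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that if $(\Z/p)^r$ acts freely on a product of $k$ spheres of total dimension $d$, then $r\le k\exp\bigl(C\sqrt{\log(2d/k)}\bigr)$, where $C$ is an absolute constant. There is no hypothesis on the prime, the dimensions, or the action on homology. The proof uses spaces of maps from a torus.
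\end{abstract}
\maketitle

\section{Introduction and results}\label{intro}
Let $p$ be a prime, and let $G=(\Z/p)^r$ act freely and cellularly on a finite CW complex
$$X\simeq S^{n_1}\times\cdots\times S^{n_k},\qquad n_i\ge1.$$
The rank conjecture (see \cite{AD}) says that $r\le k$. It was recently proved for $p=2$ in \cite{V}. For odd $p$, it was proved in \cite{He} when $k\le2$, in \cite{C} and \cite{AB} when the $n_i$ are equal, in \cite{OY} when the $n_i$ are large in terms of $k$ and their differences, and in \cite{Ha} when $p>3\sum n_i$. We do not settle the conjecture. In Theorem \ref{thm1} we prove it, at all primes, up to a factor which grows more slowly than any power of the average of the $n_i$. In Theorem \ref{thm2} we give a sharper form which takes $p$ into account, and in Theorem \ref{thm3} we extend both results to spaces such as $SU(k+1)$ and $Sp(k)$.

To state these results, put
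$$d=n_1+\cdots+n_k,\qquad n=\min n_i,\qquad \lambda=\frac d{\max(k,n)}.$$
Then $\lambda\ge1$. It is at most the average $d/k$ of the dimensions, and also at most $k\cdot\max n_i/\min n_i$. Our main theorem will be proved in Section \ref{sec2}.

\begin{thm}\label{thm1} For every prime $p$,
$$r\le 40\,k\cdot 4^{\sqrt{\log_2(64\lambda)}}.$$
\end{thm}

\begin{cor}\label{cor} If $k\to\infty$ and $\log\lambda=o((\log k)^2)$, then $r\le k^{1+o(1)}$, uniformly in $p$. In particular, this holds if the ratios $n_i/n_j$ are bounded by a fixed power of $k$.
\end{cor}

We know of two earlier bounds which apply to all products of spheres at odd primes. By \cite{B}, if the action on integral homology is trivial, then $r$ is at most the number of nonzero reduced homology groups of $X$. This gives $r\le k+\min(d,2^k)$ for arbitrary actions. An inequality of VandeBogert and Walker, announced in \cite{V}, gives $r\le k(p-1)/\log_2p$. For $X=S^3\times S^5\times\cdots\times S^{2k+1}$, for example, these bounds together with \cite{Ha} yield only $r\le k^{2+o(1)}$ uniformly in $p$, while Theorem \ref{thm1} yields $r\le k\exp(O(\sqrt{\log k}))$.

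For small primes, Theorem \ref{thm1} follows from the inequality of VandeBogert and Walker. The remaining primes are covered by the next result, which will be proved in Sections \ref{sec3} and \ref{sec4}.

\begin{thm}\label{thm2} Let $p$ be odd, and let $e$ be an integer with $2\le e\le p$ and $p^{e-1}\ge64\lambda$. Then $r\le3\cdot6^e\,k$.
\end{thm}
\noindent For example, $r\le108k$ if $p\ge64\lambda$.

The proof in \cite{V} compares the length of a complex with that of its Frobenius pullback. The geometric form of this comparison is that the fixed set of the cyclic permutation of $X^p/G$ consists of $p^r$ copies of $X/G$. Our argument is also a count of fixed sets. We replace $X^p$ by the space of maps from an $e$-dimensional torus to $X$, on which $(\Z/p)^e$ acts by translation. For $e=1$, this is the rotation of free loops used in \cite{BHM}. We obtain $p^{er}$ fixed sets, while the size of the mapping space is governed by iterated loop spaces of spheres. In effect, each circle factor gains a factor of $p$ in $\lambda$, at the cost of a factor of $6$ in the bound.

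The product structure of $X$ is not essential. The following result will be proved in Section \ref{sec5}.

\begin{thm}\label{thm3} Theorems \ref{thm1} and \ref{thm2} also hold if $X\simeq B_k$, where
$$B_k\to B_{k-1}\to\cdots\to B_0=*$$
is a tower of fibrations whose fibers are spheres of odd dimensions $n_i\ge3$, and $H^*(X;\Z)$ is an exterior algebra on classes of degrees $n_1,\ldots,n_k$. In particular, if $X\simeq SU(k+1)$ or $Sp(k)$, then $r\le k\exp(O(\sqrt{\log k}))$, uniformly in $p$.
\end{thm}

\section{Proof of Theorem \ref{thm1}}\label{sec2}
Here we deduce Theorem \ref{thm1} from Theorem \ref{thm2}. Cohomology has coefficients $\F_p$ unless others are shown. We write $b_i(Z)=\dim H^i(Z)$, $b_{\le D}(Z)=\sum_{i\le D}b_i(Z)$, and $b(Z)=\sum_i b_i(Z)$.

All composition factors of a finite module over the mod $p$ group algebra of a finite $p$-group are trivial. Hence, if $F\to Z\to B$ is a fibration with $B$ connected, and $\pi_1B$ acts on $H^*(F)$ through a finite $p$-group, then the Serre spectral sequence gives
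\begin{equation}\label{serre} b_i(Z)\le\sum_a b_a(B)\,b_{i-a}(F).\end{equation}

\begin{lem}\label{orbit} If $H$ is a subgroup of $G$, then $b(X/H)\le2^k\binom{d+r}r$.
\end{lem}
\begin{proof} Let $i$ be maximal with $H^i(X/H)\ne0$. Then $H^{i+1}(X/H;I)=0$, where $I$ is the augmentation ideal of $\F_pH$. Thus $H^i(X)=H^i(X/H;\F_pH)$ maps onto $H^i(X/H)$, and so $i\le d$. Now apply (\ref{serre}) to $X\to X/H\to BH$, using $b(X)=2^k$ and $b_{\le d}(BH)\le\binom{d+r}r$.
\end{proof}

The next proposition is the inequality of VandeBogert and Walker mentioned above. We include a proof, since \cite{V} only announces it for odd $p$.

\begin{prop}\label{small} We have $p^r\le2^{k(p-1)}$.
\end{prop}
\begin{proof} Up to $G$-homotopy equivalence, we may take $X$ to be a finite free simplicial $G$-set. Let $G$ act diagonally on $X^p$, and let $\Z/p$ act on $X^p/G$ by cyclic permutation. The fixed points are the orbits of the points $(x,gx,\ldots,g^{p-1}x)$ with $g\in G$, and they form $p^r$ disjoint copies of $X/G$. By Smith theory (\cite[Ch.~III]{Br}), the total mod $p$ Betti number of the fixed set is at most that of the whole complex. Applying (\ref{serre}) to $X^{p-1}\to X^p/G\to X/G$, we obtain
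$$p^r\,b(X/G)\le b(X^p/G)\le2^{k(p-1)}\,b(X/G).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}] Let $y=\sqrt{\log_2(64\lambda)}$, so that $y\ge\sqrt6$. If $p\le4^y$, then $r\le k(p-1)<k\cdot4^y$ by Proposition \ref{small}.

If $p>4^y$, let $e=1+\lceil y/2\rceil$. Then $p$ is odd, $2\le e<2+y/2<p$, and $p^{e-1}\ge2^{y^2}=64\lambda$. By Theorem \ref{thm2},
$$r\le108\cdot6^{y/2}k=108\,(\sqrt6/4)^y\cdot4^yk\le40\cdot4^yk.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec3}
From now on, $p$ and $e$ are as in Theorem \ref{thm2}. We write
$$\Lambda=\Z_{(p)},\qquad q=p^e,\qquad \nu=\max(1,n-e),\qquad m=\lfloor\nu/2\rfloor.$$

Let $G_0$ be the kernel of the action of $G$ on the $k$-dimensional space of indecomposables of $H^*(X;\Q)$. Then $G/G_0$ has rank at most $k$. The finite group $G_0$ acts unipotently, hence trivially, on $H^*(X;\Q)$, and so also on $H^*(X;\Z)$. After replacing $G$ by $G_0$, it suffices to prove
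\begin{equation}\label{goal} r\le2\cdot6^ek\end{equation}
under the assumption that \emph{$G$ acts trivially on $H^*(X;\Z)$}. We assume this in the present section and the next.

Let $X'$ be the $p$-localization of $X$, constructed functorially as in \cite{BK}. Then $G$ acts on $X'$, and $X'\simeq\prod S^{n_i}_{(p)}$. For $H\subset G$, the Borel construction $X'_{hH}$ has the same mod $p$ cohomology as $X/H$. Let $w_i\in H^{n_i}(X';\Lambda)$ be the class of the $i$th sphere.

Let $T=\R^e/\Z^e$, let $E\cong(\Z/p)^e$ be its subgroup of elements killed by $p$, and let $\pi:T\to\Tb=T/E$ be the quotient map. Note that
\begin{equation}\label{pi}\pi^*:H^a(\Tb;\Lambda)\to H^a(T;\Lambda)\text{ is injective with image }p^aH^a(T;\Lambda).\end{equation}
For $\phi\in\Hom(E,G)$, we call a map $f:T\to X'$ \emph{$\phi$-equivariant} if $f(t+\eps)=\phi(\eps)f(t)$ for all $t\in T$ and $\eps\in E$. We call a map $f:T\to X'$ \emph{admissible} if $f^*w_i=0$ for every $i$ with $n_i$ even.

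We will use the following two propositions, whose proofs are in Section \ref{sec4}.

\begin{prop}\label{few} There is a set $\cC$ of at most $p^{e2^{e-1}k}$ homotopy classes of admissible maps $T\to X'$ such that, for every $\phi\in\Hom(E,G)$, some class in $\cC$ contains a $\phi$-equivariant map.
\end{prop}

\begin{prop}\label{size} Let $F$ be the component of an admissible map in the space $\Map_*(T,X')$ of based maps. Then, for all $D\ge0$,
$$b_{\le D}(F)\le\exp\bigl(D/(q\nu)\bigr)\cdot p^{(3/2)6^ek}.$$
\end{prop}

The group $G\times E$ acts on $\Map(T,X')$ by $((g,\eps)f)(t)=gf(t-\eps)$, and $E$ preserves each component. Let $\cM$ be the union of the components corresponding to classes in $\cC$, together with their translates by $G$. Let $Z=\cM_{hG}$, which is an $E$-space. We first show that $Z$ has many cohomology classes of low degree.

\begin{lem}\label{lower} If $D=2q(m+r)$, then $q^r\binom{m+r}r\le2^e\,b_{\le D}(Z)$.
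\end{lem}
\begin{proof} Let $x_1,\ldots,x_r\in H^2(BG)$ and $u_1,\ldots,u_e\in H^2(BE)$ be the Bocksteins of bases of $H^1$. Let $U$ be the $\F_p$-span of the $u_i$, let $S=\F_p[u_1,\ldots,u_e]$, and let $K$ be its field of fractions. We estimate in two ways the rank $\rho$ of the $S$-submodule of $H^*_E(Z)=H^*_{G\times E}(\cM)$ generated by the classes of degree at most $D$.

Let $C$ be the singular cochain complex of $Z$, a complex of $\F_pE$-modules, and let $C'\subset C$ be its truncation with cohomology $H^{\le D}(Z)$. Each class of degree at most $D$ in $H^*_E(Z)=H^*(E;C)$ comes from $H^*(E;C')$. The latter $S$-module has a filtration with at most $b_{\le D}(Z)$ quotients, each a subquotient of a shift of $H^*(BE)$. Since $H^*(BE)$ has rank $2^e$ over $S$, we obtain $\rho\le2^eb_{\le D}(Z)$.

For $\phi\in\Hom(E,G)$, let $N_\phi$ be the $G$-space of $\phi$-equivariant maps in $\cM$. It is nonempty by Proposition \ref{few}. We claim that the kernel of
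$$\F_p[x_1,\ldots,x_r]\to H^*_G(N_\phi)$$
is contained in $(x_1,\ldots,x_r)^{m+1}$. For $m=0$, this holds because $N_\phi$ is nonempty. If $m>0$, then $2m\le n-e$. In this case $\Map(T,X')$ is connected, and so $N_\phi$ is the whole space of sections of a bundle over $\Tb$ with $(n-1)$-connected fiber $X'$. It is therefore $(n-e-1)$-connected, and $H^i(BG)\to H^i_G(N_\phi)$ is injective for $i\le n-e$. This proves the claim.

The graph of $\phi$ acts trivially on $N_\phi$. Hence $H^*_{G\times E}(N_\phi)\cong H^*_G(N_\phi)\otimes H^*(BE)$, by an isomorphism under which the class $x_j$ corresponds to $x_j\otimes1+1\otimes\phi^*x_j$. As $\phi$ varies, $(\phi^*x_1,\ldots,\phi^*x_r)$ runs through $U^r$. By the claim, a polynomial in $S[x_1,\ldots,x_r]$ which is zero in $H^*_{G\times E}(\cM)$ must vanish to order at least $m+1$ at every point of $U^r\subset K^r$.

Now let
$$\Theta(x)=\prod_{u\in U}(x-u),$$
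the polynomial of degree $q$ whose coefficients are, up to sign, the Dickson invariants of $U$ (\cite{Dick}). The ideal $J=(\Theta(x_1),\ldots,\Theta(x_r))$ of $K[x_1,\ldots,x_r]$ is the product of the maximal ideals of the $q^r$ points of $U^r$. By the Chinese Remainder Theorem, $J^{m+1}$ consists of all polynomials vanishing to order at least $m+1$ at these points. Since $K[x_1,\ldots,x_r]$ is free over $K[\Theta(x_1),\ldots,\Theta(x_r)]$ on the monomials with all exponents less than $q$, the polynomials
$$\prod_{j=1}^rx_j^{\alpha_j}\,\Theta(x_j)^{\gamma_j},\qquad0\le\alpha_j<q,\quad\gamma_j\ge0,\quad\sum\gamma_j\le m,$$
are linearly independent over $K$ modulo $J^{m+1}$. Their images in $H^*_E(Z)$ are therefore linearly independent over $S$. There are $q^r\binom{m+r}r$ of them, and each is homogeneous of cohomological degree at most $D$. Thus $\rho\ge q^r\binom{m+r}r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}] Suppose that (\ref{goal}) fails, and let $D=2q(m+r)$. Then $D/(q\nu)\le2r$, as is seen by treating $\nu=1$ and $\nu\ge2$ separately.

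The space $Z$ has at most $|\cC|$ components. Each has the form $M_{hH}$, where $M$ is the component of $\Map(T,X')$ corresponding to a class in $\cC$, and $H\subset G$ is its stabilizer. Evaluation at $0\in T$ gives fibrations $M\to X'$ and $M_{hH}\to X'_{hH}$ with the same fiber $F$. Up to homotopy, $X'$ is the product of a simply connected space and a connected topological abelian group, and for the latter the evaluation fibration is trivial. Hence $F$ is a single component of $\Map_*(T,X')$, and $\pi_1X'$ acts trivially on $H^*(F)$. So $\pi_1(X'_{hH})$ acts through $H$, and (\ref{serre}) applies. With Lemma \ref{orbit} and Propositions \ref{few} and \ref{size}, it gives
$$b_{\le D}(Z)\le p^{e2^{e-1}k}\cdot2^k\tbinom{d+r}r\cdot\exp(2r)\,p^{(3/2)6^ek}.$$
Since $e+1+e2^{e-1}\le6^e/2$, Lemma \ref{lower} now yields
\begin{equation}\label{main}q^r\tbinom{m+r}r\le\exp(2r)\tbinom{d+r}r\,p^{2\cdot6^ek}.\end{equation}

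We have $m\ge(n-e-1)/2$, and $r\ge\max(k,e+1)$ because (\ref{goal}) fails. Thus $m+r\ge\max(k,n)/2$, and so $(d+r)/(m+r)\le2\lambda+1\le3\lambda$. Using $m+i\ge(m+r)i/r$ for $1\le i\le r$, we obtain
$$\frac{\binom{d+r}r}{\binom{m+r}r}=\prod_{i=1}^r\frac{d+i}{m+i}\le\Bigl(\frac{d+r}{m+r}\Bigr)^r\,\frac{r^r}{r!}\le(3\lambda)^r\exp(r).$$
As $3\exp(3)<64$, (\ref{main}) implies $q^r\le(64\lambda)^rp^{2\cdot6^ek}$. But $q\ge64\lambda p$ by hypothesis, and hence $r\le2\cdot6^ek$, a contradiction.
\end{proof}

\section{Proofs of the propositions on maps from a torus}\label{sec4}
This section contains the proofs of Propositions \ref{few} and \ref{size}. All spheres are localized at $p$.

We use the following results of Serre (\cite{S}). If $N$ is even, then $\Omega S^N\simeq S^{N-1}\times\Omega S^{2N-1}$. If $a<2p$, then $\pi_aS^N=0$, except that $\pi_NS^N=\Lambda$ and, for even $N$, $\pi_{2N-1}S^N=\Lambda$. The latter group is generated by the Whitehead square and is detected by the Hopf invariant, and the corresponding $k$-invariant is a unit multiple of the square of the fundamental class. Recall that $e\le p$.

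For $\phi\in\Hom(E,G)$, let $X_\phi$ be the quotient of $T\times X'$ by the action $\eps(t,x)=(t+\eps,\phi(\eps)x)$. It is a bundle over $\Tb$ with fiber $X'$, and its sections are the $\phi$-equivariant maps. The following lemma will take care of the even-dimensional spheres.

\begin{lem}\label{even} If $n_i$ is even, then $1\times w_i\in H^*(T\times X';\Lambda)$ is pulled back from $X_\phi$.
\end{lem}
\begin{proof} Let $R$ be the image of $H^*(X_\phi;\Lambda)$ in $H^*(T;\Lambda)\otimes H^*(X';\Lambda)$. By the leading term of a nonzero element of this tensor product, we mean its nonzero component of lowest degree in the first factor.

Since $G$ acts trivially on cohomology, (\ref{pi}) shows that the $E_2$-term of the Serre spectral sequence of $X_\phi\to\Tb$ injects into that of $T\times X'\to T$. So both spectral sequences collapse. It follows that a nonzero element of $H^a(T;\Lambda)\otimes H^*(X';\Lambda)$ is the leading term of an element of $R$ if and only if it is divisible by $p^a$.

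Write $w=1\times w_i$, and suppose $w\notin R$. Choose $w+\eta\in R$, of degree $n_i$, such that the leading term $\eta_a$ of $\eta$ has degree $a\ge1$ in the first factor, with $a$ as large as possible. Multiplication by $w_i$ is split injective on $H^j(X';\Lambda)$ for $j<n_i$. Since $w^2=0$, the element $(w+\eta)^2$ of $R$ has leading term $2w\eta_a$. Hence $2w\eta_a$ is divisible by $p^a$, and therefore so is $\eta_a$. We may then subtract from $w+\eta$ an element of $R$ with leading term $\eta_a$. This either gives $w\in R$ or increases $a$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{few}] Let $X_a$ be the $a$th stage of a functorial Postnikov tower of the simple space $X'$. Then $G$ acts on the tower, and $X_a\to X_{a-1}$ is a fibration with fiber $K(L_a,a)$, where $L_a=\pi_aX'$.

For $a\le e$, the $\Lambda$-module $L_a$ is free on the inclusions $\iota_i$ of the spheres with $n_i=a$ and the Whitehead squares $[\iota_i,\iota_i]$ with $n_i$ even and $2n_i-1=a$. We claim that $G$ acts trivially on $L_a$. For even $a$, this holds because $L_a$ embeds in homology. Thus the Whitehead squares are fixed. For odd $a$, the quotient of $L_a$ by the Whitehead squares embeds in homology. So the action is unipotent, and hence trivial, since $G$ is finite and $L_a$ is torsion-free.

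For $0\le a\le e$, we construct a set $\cC_a$ of homotopy classes of maps $T\to X_a$ such that
\begin{itemize}
\item[i.] for each $\phi$, some class in $\cC_a$ contains a $\phi$-equivariant map;
\item[ii.] each class in $\cC_a$ pulls $w_i$ back to $0$ whenever $n_i\le a$ is even.
\end{itemize}
We start with $X_0=*$ and the unique class.

Suppose that $\cC_{a-1}$ has been constructed, and choose a representative $g_c$ of each $c\in\cC_{a-1}$. The $k$-invariant of $X_a\to X_{a-1}$ has as its only nonzero components unit multiples of the classes $w_i^2$ with $n_i$ even and $2n_i=a+1$. By (ii), each $g_c$ lifts to $X_a$. The vertical homotopy classes of its lifts form a torsor under $H^a(T;L_a)$.

Let $f$ be a $\phi$-equivariant map homotopic to $g_c$. A homotopy identifies the torsor of lifts of $f$ with that of $g_c$. Regard $f$ as a section over $\Tb$. The obstruction to an equivariant lift of $f$ lies in $H^{a+1}(\Tb;L_a)$, with trivial coefficients, and its image under $\pi^*$ is the obstruction to a nonequivariant lift. By (\ref{pi}), it is zero. Thus $f$ has an equivariant lift. Altering this lift by $z\in H^a(\Tb;L_a)$ alters its nonequivariant class by $\pi^*z$.

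{\bf Case 1}: $a$ is odd. For each $c$, choose one lift of $g_c$ from each orbit of the subgroup $\pi^*H^a(\Tb;L_a)$, and let $\cC_a$ consist of the classes of these lifts. Then (i) and (ii) hold. By (\ref{pi}),
$$|\cC_a|\le p^{a\binom ea\rk L_a}\,|\cC_{a-1}|.$$

{\bf Case 2}: $a$ is even. The lifts of $g_c$ are classified by the pullbacks of the $w_i$ with $n_i=a$. Choose the lift for which these are all $0$, and let $\cC_a$ consist of the classes of the chosen lifts. Then (ii) holds, and $|\cC_a|\le|\cC_{a-1}|$. The map $X'\to X_a$ is $(a+1)$-connected, so Lemma \ref{even} holds with $X_a$ in place of $X'$ when $n_i=a$. Hence an equivariant lift of $f$ pulls each such $w_i$ back to an element of $\pi^*H^a(\Tb;\Lambda)$. We may therefore alter it equivariantly so that these pullbacks vanish, which gives (i).

Since $T$ has dimension $e$, we have $[T,X']=[T,X_e]$, and each $\phi$-equivariant map to $X_e$ lifts to a $\phi$-equivariant map to $X'$. Take $\cC=\cC_e$. Its classes are admissible, by (ii) when $n_i\le e$ and for dimensional reasons when $n_i>e$. The ranks of the $L_a$ for odd $a\le e$ add up to at most $k$, and $a\binom ea\le e2^{e-1}$. This gives the bound on $|\cC|$.
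\end{proof}

For Proposition \ref{size}, fix $D$, let $s=1/(q\nu)$, and for a connected space $W$ put
$$\sigma(W)=\log_p\sum_{i\le D}b_i(W)\exp(-si).$$
Then $b_{\le D}(W)\le\exp(sD)\,p^{\sigma(W)}$. By (\ref{serre}), for a fibration of connected spaces with trivial action on the cohomology of the fiber, $\sigma$ of the total space is at most the sum of its values on the base and the fiber. Let $\Omega^j_0$ denote the base component of the $j$-fold loop space.

\begin{lem}\label{loops} Let $N\ge1$ be odd, $0\le j\le p$, and $\ell\in\Z$. If $s\cdot\max(1,N-j)\ge p^{-\ell}$, then $\sigma(\Omega^j_0S^N)\le2^{j+\ell}$.
\end{lem}
\begin{proof} Let $\mu=\max(1,N-j)$. If $j\le1$, the Poincar\'e series of $\Omega_0^jS^N$ is bounded termwise by $1/(1-t^\mu)$. Hence
$$p^{\sigma(\Omega_0^jS^N)}\le\frac1{1-\exp(-s\mu)}\le1+\frac1{s\mu}\le1+p^\ell.$$
This suffices, since $\log_p(1+p^\ell)$ is at most $\ell+1\le2^\ell$ when $\ell\ge0$, and at most $p^\ell\le2^\ell$ when $\ell<0$.

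For $j\ge2$, we use induction on $j$ and, for fixed $j$, descending induction on $N$, treating all $\ell$ at once. We have $\sigma(\Omega^j_0S^N)=0$ if $N-j>D$ or $N=1$. Let $N=2h+1$ with $h\ge1$. By \cite{T} (see also \cite[Ch.~5]{N}), there are $p$-local fibration sequences
$$J_{p-1}\to\Omega S^{2h+1}\to\Omega S^{2hp+1},\qquad S^{2h-1}\to\Omega J_{p-1}\to\Omega S^{2hp-1},$$
where $J_{p-1}$ is the $(p-1)$st stage of the James construction on $S^{2h}$. We loop the first $j-1$ times and the second $j-2$ times.

Note that $2hp-j\ge p\mu$. Indeed, if $\mu=N-j$, the difference is $p(j-1)-j\ge0$, and if $\mu=1$, the inequality follows from $j\le p$. In particular, the bases of both looped fibrations are simply connected, so we may pass to base components. This gives
\begin{eqnarray*}\sigma(\Omega_0^jS^{2h+1})&\le&\sigma(\Omega_0^{j-2}S^{2h-1})+\sigma(\Omega^{j-1}S^{2hp-1})+\sigma(\Omega^jS^{2hp+1})\\
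&\le&2^{(j-2)+\ell}+2^{(j-1)+(\ell-1)}+2^{j+(\ell-1)}\ =\ 2^{j+\ell}.\end{eqnarray*}
Here the induction hypothesis was used with $\ell$ for the first term, and with $\ell-1$ for the other two.
\end{proof}

\begin{proof}[Proof of Proposition \ref{size}] We have $F\simeq\prod F_i$, where $F_i$ is the component of a map $f$ in $\Map_*(T,S^{n_i})$, and $f^*w_i=0$ if $n_i$ is even. It suffices to show that $\sigma(F_i)\le\frac32\cdot6^e$. Fix $i$, and write $N=n_i$.

Give $T$ its product cell structure, with $\binom ej$ cells of dimension $j$, and build it from the base point one cell at a time. Let $A\subset B$ be consecutive subcomplexes, differing by a $j$-cell. Restriction $\Map_*(B,S^N)\to\Map_*(A,S^N)$ is a principal fibration with fiber $\Omega^jS^N$. A loop at $f|A$, together with $f|B$, defines a map
$$g:W'=(A\times S^1)\cup(B\times *)\to S^N.$$
The complex $W=B\times S^1$ is obtained from $W'$ by attaching one $(j+1)$-cell. Let $\theta\in\pi_jS^N$ be the composite of its attaching map with $g$. The loop acts on the fiber by translation by $\pm\theta$.

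We claim that $\theta=0$. There are only two cases in which $\pi_jS^N\ne0$, and in both we use that the cellular differentials of $W$ are zero. If $j=N$, then the attaching map is zero in homology, and so $\theta$ has degree $0$. If $N$ is even and $j=2N-1$, then $g$ extends to a map $W\to S^N\cup_\theta D^{2N}$ which is injective on $H^{2N}(-;\Lambda)$. The pullback of the $N$-dimensional class restricts to $f^*w_i=0$ on $B\times *$. It is thus a multiple of the class of $S^1$, and has square $0$. So $\theta$ has Hopf invariant $0$. This proves the claim.

It follows that the component of $f|B$ fibers over the component of $f|A$ with fiber $\Omega^j_0S^N$ and trivial action on its cohomology. Therefore
\begin{equation}\label{cells}\sigma(F_i)\le\sum_{j=1}^e\tbinom ej\,\sigma(\Omega^j_0S^N).\end{equation}
For $j\le e$, we have $s\cdot\max(1,N-j)\ge s\nu=p^{-e}$. If $N$ is odd, Lemma \ref{loops} gives $\sigma(\Omega^j_0S^N)\le2^{j+e}$. If $N$ is even, it gives $\sigma(\Omega^j_0S^N)\le\frac32\cdot2^{j+e}$, since $\Omega^j_0S^N\simeq\Omega_0^{j-1}S^{N-1}\times\Omega^j_0S^{2N-1}$. In either case, (\ref{cells}) is at most $\frac32\cdot2^e\cdot3^e$, as required.
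\end{proof}

\section{Towers of spherical fibrations}\label{sec5}
We conclude by checking that the argument applies to the spaces of Theorem \ref{thm3}.

\begin{proof}[Proof of Theorem \ref{thm3}] The space $X$ is simply connected and $(n-1)$-connected. Its integral cohomology is free of rank $2^k$, is generated by $k$ classes, and vanishes above degree $d$. Hence Sections \ref{sec2} and \ref{sec3} apply without change once Propositions \ref{few} and \ref{size} are proved for $X$. Every map $T\to X'$ is now admissible.

Localize the tower at $p$. For even $a<2p$, we have $\pi_aS^{n_i}=0$, and so $\pi_aB_i=0$ by induction on $i$. Thus, for $a\le e$, each boundary map $\pi_{a+1}B_{i-1}\to\pi_aS^{n_i}$ has zero source or zero target. It follows that the modules $L_a=\pi_aX'$ with $a\le e$ are free, vanish for even $a$, and have total rank at most $k$. Since $H^*(X;\Q)$ is an exterior algebra, $X$ is rationally a product of Eilenberg--MacLane spaces. Hence these $L_a$ embed in homology, and all $k$-invariants of $X'$ are rationally trivial.

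Consequently $G$ acts trivially on $L_a$, and each $k$-invariant pulls back to zero in the torsion-free group $H^{a+1}(T;L_a)$. These are the facts used in the proof of Proposition \ref{few}, where now only Case 1 is needed.

For Proposition \ref{size}, we build $T$ one cell at a time as before, with $X'$ in place of $S^N$. Each class $\theta\in L_j$ is zero in homology, and hence is zero. So
$$\sigma(F)\le\sum_{j=1}^e\tbinom ej\,\sigma(\Omega_0^jX').$$
Since the boundary maps vanish, $\Omega^j_0S^{n_i}\to\Omega_0^jB_i\to\Omega_0^jB_{i-1}$ is a principal fibration of connected spaces for $1\le j\le e$. By Lemma \ref{loops}, $\sigma(\Omega^j_0X')\le k\,2^{j+e}$, and so $\sigma(F)\le6^ek$, which is enough.

Finally, $SU(k+1)$ and $Sp(k)$ have such towers, in which the $B_i$ are Stiefel manifolds. For these groups, $\lambda\le d/k\le2k+1$.
\end{proof}

\end{document}
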